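\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\g}{\mathrm{g}}
\newcommand{\me}{\mathbf{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kB}{\mathcal{B}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kD}{\mathcal{D}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kN}{\mathcal{N}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\kU}{\mathcal{U}}
\newcommand{\kV}{\mathcal{V}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
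\newtheorem{thm}[lem]{Theorem}
\newtheorem{Def}[lem]{Definition}
\numberwithin{equation}{section}

\title[Polynomial growth of fluctuations in Euclidean FPP]{Polynomial growth of the non-random fluctuation in Euclidean first-passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nakajima showed that the non-random fluctuation of Euclidean first-passage percolation at distance $n$ is at least of order $\log\log n$. We prove that it is at least a positive power of $n$, in every dimension $d\geq 2$. We also obtain a polynomial lower bound on the variance of the passage time in every dimension and direction, both for the Euclidean model and for lattice models whose weights have finite mean and an almost everywhere continuous density. The proof conditions on the optimal path and applies the FKG and Brunn--Minkowski inequalities to the weights along it.
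\end{abstract}

\maketitle

\section{Introduction}

First-passage percolation (FPP) describes distances in a random medium. These distances grow linearly, and a basic question is how far they deviate from linear growth. Power laws are predicted in the plane, while in high dimensions even the predictions have been debated. We refer to \cite{ADH} for a survey. The purpose of this paper is to show that the deviations are polynomially large in all dimensions.

We work with the Euclidean model of Howard and Newman \cite{HN97}. Fix $d\geq2$ and $\alpha>1$, and let $\Xi\subset\R^d$ be a Poisson point process of unit intensity. Write $D(x)$ for the point of $\Xi$ nearest to $x$, with a fixed rule for ties. A finite sequence $\gamma=(x_i)_{i=0}^\ell$ in $\Xi$ is called a path, and we put
\[
\T(\gamma)=\sum_{i=1}^\ell|x_i-x_{i-1}|^\alpha,\qquad \T(x,y)=\inf_{\gamma:D(x)\to D(y)}\T(\gamma).
\]
Almost surely the infimum is attained, and distinct self-avoiding paths with the same endpoints have distinct passage times \cite[Proposition~1.1 and its proof]{HN01}. The self-avoiding minimizer $\Gamma(x,y)$ is the \emph{optimal path}.

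The function $\T$ satisfies the triangle inequality, and its law is invariant under rigid motions. Consequently there is a \emph{time constant} $\g$, positive by \cite{HN97}, such that
\begin{equation}\label{eq:g}
\lim_{|x|\to\infty}\frac{\E\T(0,x)}{|x|}=\g\qquad\text{and}\qquad \E\T(0,x)\geq\g|x|\quad\text{for all }x.
\end{equation}
The difference $\E\T(0,x)-\g|x|$ is known as the \emph{non-random fluctuation}, and $\T(0,x)-\E\T(0,x)$ as the \emph{random fluctuation}.

\subsection{Main results}

Set $\phi(t)=\sqrt{t/\Var(\T(0,t\me_1))}$. The main theorem of \cite{N20} is the inequality
\begin{equation}\label{eq:old}
\E\T(0,x)-\g|x|\geq c\log\phi(|x|).
\end{equation}
With the variance bound of \cite{BDG}, this gives $c\log\log|x|$. No variance bound can make it give more than $C\log|x|$, because $\phi(t)\leq C\sqrt t$. We replace it by a power. In the next three theorems, $\beta>0$ is a constant depending only on $d$.

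\begin{thm}\label{thm:main}
For all $d\geq2$ and $\alpha>1$ there is $c>0$ such that, whenever $|x|\geq1$,
\[
\E\T(0,x)-\g|x|\geq c|x|^\beta.
\]
\end{thm}

The random fluctuation obeys a bound of the same form.

\begin{thm}\label{thm:var}
For all $d\geq 2$, $\alpha>1$ and sufficiently large $|x|$,
\[
\inf_{u\in\R}\E|\T(0,x)-u|\geq|x|^\beta,\qquad\text{and hence}\qquad\Var(\T(0,x))\geq|x|^{2\beta}.
\]
\end{thm}

The core of the proof is a statement about arbitrary finite graphs, so it also applies to the classical model.

\begin{thm}\label{thm:lattice}
Give the nearest-neighbor edges of $\Z^d$, $d\geq2$, i.i.d.\ nonnegative weights with finite mean and with a density that is continuous Lebesgue-almost everywhere. Let $\T^{\rm lat}$ be the corresponding passage time. For all $x\in\Z^d$ with $|x|$ sufficiently large,
\[
\sup_{u\in\R}\P\big(|\T^{\rm lat}(0,x)-u|\leq|x|^\beta\big)\leq|x|^{-\beta}.
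\]
In particular, $\Var(\T^{\rm lat}(0,x))\geq\frac12|x|^{2\beta}$.
\end{thm}

The value of $\beta$ given by the proof is very small, and we have not tried to optimize it.

\subsection{Related works}

Upper bounds of order $|x|^{1/2+o(1)}$ on both fluctuations are due to Kesten \cite{Kes93} and Alexander \cite{Alex97} on the lattice, and to Howard and Newman \cite{HN01} in our model. For rotationally invariant Riemannian models, upper bounds with an exponent below $1/2$ appear in \cite{BSS26} for $d=2$ and in \cite{AB26} for all $d$.

Divergence of the non-random fluctuation was established by Nakajima, first on $\Z^d$ in certain directions \cite{N19} and then in the form \eqref{eq:old}. Hassler \cite{Has25} obtained $c\sqrt{\log|x|}$ in all directions of $\Z^2$ for a class of weights. Relations between the exponents of the two fluctuations are studied in \cite{ADH15}.

The earlier polynomial lower bounds known to us are planar. Newman and Piza \cite{NP95} proved one for the variance in directions of curvature of the limit shape, and Howard \cite{How00} treated the Euclidean model. Basu, Sidoravicius and Sly \cite[Theorem~3]{BSS23} state that the non-random fluctuation is comparable to the standard deviation for a class of planar models that includes ours, with the verification of their hypotheses deferred to a companion paper. We do not improve on these planar exponents. The new content of Theorems~\ref{thm:main} and~\ref{thm:var} is the case $d\geq3$. There, to our knowledge, \eqref{eq:old} was the best bound on the non-random fluctuation, and the variance was not known to diverge in either the Euclidean or the lattice model. Theorem~\ref{thm:lattice} appears to be new for $d=2$ as well, where the known bounds in a prescribed direction are logarithmic \cite{NP95,PP94,DHHX,BC20,Elb24}.

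We borrow two ideas from \cite{N19,N20}. The first is to bound the non-random fluctuation by the expected cost of forcing the path through an intermediate point. The second is to select that point from a well-separated transversal family. Hassler \cite[Section~1.3]{Has25} pointed out that a local lower bound on the random fluctuation can be turned in this way into a bound on the non-random one. Our main work is to prove such a local bound. The planting of local configurations in Section~\ref{sec:poisson} is a modification argument in the tradition of van den Berg and Kesten \cite{BK93}. The counting in Section~\ref{sec:polytope} is reminiscent of the study of points of increase of random walks \cite{Per96} and of packing arguments for private counting \cite{DNPR}.

\subsection{Notation and terminology}\label{sec:notation}

\begin{itemize}
\item $\B(x,r)$ is the closed ball with center $x$ and radius $r$, and $\B(r)=\B(0,r)$. The standard basis is $(\me_i)$. Cardinality is denoted by $\sharp$ and Lebesgue measure by $\Vol$.
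\item $\T_n=\T(0,n\me_1)$ for real $n\geq 0$, and $\T(a,y,b)=\T(a,y)+\T(y,b)$.
\item A path \emph{visits} a set if one of its vertices lies in that set. A \emph{step} is a pair of consecutive vertices.
\item The constants $c,C>0$ do not depend on $n$ and may change from line to line.
\end{itemize}

We use the following published results. In (F1)--(F3), $\mu$ is the uniform distribution on a compact convex set $\Omega\subset\R^\ell$ of positive volume.
\begin{itemize}
\item[(F1)] (FKG inequality \cite{KR80}.) If $\Omega$ is closed under coordinatewise maximum and minimum, then $\mu(\kU\cap\kV)\geq\mu(\kU)\mu(\kV)$ whenever $\kU,\kV$ are both increasing or both decreasing. The hypothesis holds if $\Omega$ is defined by bounds on coordinates and on differences of two coordinates.
\item[(F2)] (Brunn--Minkowski inequality.) For compact $\kA,\kB\subset\Omega$ and $\theta\in(0,1)$, we have $\mu(\theta\kA+(1-\theta)\kB)\geq\mu(\kA)^\theta\mu(\kB)^{1-\theta}$.
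\item[(F3)] (\cite[Section~5]{LV07}.) Let $Y$ be an affine function with mean $0$ and standard deviation $\sigma>0$ under $\mu$. Then $Y$ has a log-concave density bounded by $1/\sigma$, $\mu(Y\geq0)\geq1/e$, and $\mu(|Y|\geq u\sigma)\leq e^{1-u}$ for $u\geq0$. In particular $\mu(Y\geq\sigma/10)\geq1/4$.
\item[(F4)] (\cite[Theorems~2.1 and~2.2]{HN01}.) For every $\kappa>0$ there are $c,C>0$ such that $\P(|\T_t-\g t|\geq t^{1/2+\kappa})\leq C\exp(-ct^c)$ for all $t\geq1$.
\end{itemize}

\section{Proof of the main theorem}

We start with some routine estimates, which are proved in the Appendix.

\begin{prop}\label{prop:regular}
Fix $\kappa\in(0,1/4]$. For large $n$ there is an event $\kR_n$ with $\P(\kR_n^c)\leq n^{-2d}$ on which the following hold.
\begin{itemize}
\item[(R1)] For $x\in\B(10n)$, we have $\Xi\cap\B(x,\log n)\neq\emptyset$ and $\sharp(\Xi\cap\B(x,1))\leq\log n$.
\item[(R2)] For $x,y\in\B(10n)$,
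\[
\T(x,y)\leq(1+|x-y|)(3\log n)^\alpha\quad\text{and}\quad\big|\T(x,y)-\g|x-y|\big|\leq n^{1/2+\kappa}.
\]
\item[(R3)] For $x,y\in\B(2n)$, the path $\Gamma(x,y)$ stays in $\B(5n)$ and its steps have length at most $C\log n$.
\end{itemize}
\end{prop}

The key estimate says that the points near the origin already produce polynomial fluctuations.

\begin{prop}\label{prop:local}
There are $\zeta=\zeta(d)\in(0,1/2)$ and $C>0$ such that the following holds for large $n$. If $|a|,|b|\in[n,2n]$ and $W$ is a real random variable determined by $\Xi\setminus\B(\sqrt n)$, then
\[
\P\big(|\T(a,0,b)-W|\geq n^\zeta\big)\geq(\log n)^{-C}.
\]
\end{prop}

We first deduce the two Euclidean theorems, with any $\beta\leq\zeta/2$. Theorem~\ref{thm:var} is the case $n=|x|$, $a=b=x$, $W=2u$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By rotational invariance we may take $x=n\me_1$. Suppose first that $n$ is large. Put $\kappa=\zeta/12$, $a=-n\me_1$, $b=n\me_1$ and
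\[
\bL_n=\{jn^{1/2+2\kappa}\me_2:\ j\in\Z,\ 1\leq j\leq n^\kappa\}.
\]
Every $y\in\bL_n$ satisfies $n\leq|y-a|=|y-b|\leq n+n^{6\kappa}$.

On $\kR_n$, the path $\Gamma(a,b)$ visits at most one of the balls $\B(y,\sqrt n)$, $y\in\bL_n$. Indeed, if it passed through a point $p$ of one ball and later through a point $p'$ of another, (R2) would give
\[
\g(n^{1/2+2\kappa}-2\sqrt n)-n^{1/2+\kappa}\leq\T(p,p')=\T(a,p')-\T(a,p)\leq Cn^{1/2+\kappa},
\]
which is false for large $n$. So we can fix $y\in\bL_n$ whose ball is visited with probability at most $3n^{-\kappa}$.

Let $W$ be the passage time from $a$ to $b$ in the configuration $\Xi\setminus\B(y,\sqrt n)$. If the ball is not visited, then $W=\T(a,b)$. Since $\T(a,y,b)\geq\T(a,b)$ always, Proposition~\ref{prop:local}, translated by $y$, gives
\begin{equation}\label{eq:detour}
\E[\T(a,y,b)-\T(a,b)]\geq n^\zeta\big((\log n)^{-C}-3n^{-\kappa}\big).
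\end{equation}
For $t\leq 1$ we have $\T_t\leq(2|D(0)|+2)^\alpha$, so subadditivity yields $\E\T_t\leq C(1+t)$ for all $t$. Hence $\E\T(a,y,b)=2\E\T_{|y-a|}\leq2\E\T_n+Cn^{6\kappa}$. By \eqref{eq:g}, the left side of \eqref{eq:detour} is therefore at most $2(\E\T_n-\g n)+Cn^{\zeta/2}$. It follows that $\E\T_n-\g n\geq n^{\zeta/2}$ for all real $n\geq k$, where $k$ is a large integer. For general $n\geq1$, subadditivity gives
\[
k(\E\T_n-\g n)\geq\E\T_{kn}-\g kn\geq n^{\zeta/2}.\qedhere
\]
\end{proof}

Proposition~\ref{prop:local} will be derived from a result in which geometry plays no role.

\begin{prop}\label{prop:graph}
For every $q\geq1$ there are $\eta\in(0,1)$ and $m_0$ with the following property. Let $m\geq m_0$ be an integer and $G$ a connected simple graph with at most $m^q$ vertices. Let the edge weights $\omega_e$ be independent and uniform on intervals $[\underline\omega_e,\overline\omega_e]\subset[0,\infty)$, which may be single points. Assume that almost surely any two vertices are joined by a unique optimal self-avoiding path.

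Fix two vertices and $\rho>0$. Let $T$ be the passage time between them, and let $\kN$ be the number of edges $e$ of their optimal path with $\omega_e\geq\underline\omega_e+\rho$. Then, for every $u\in\R$,
\[
\P\big(|T-u|\leq\rho m^\eta,\ \kN\geq m\big)\leq m^{-\eta}.
\]
\end{prop}

We shall see that, given the optimal path and all weights off it, the weights on it are uniformly distributed on a polytope of the following kind.

\begin{Def}\label{def:polytope}
For $x\in\R^\ell$, put $S_0=0$ and $S_t=x_1+\dots+x_t$. An \emph{interval polytope} is a set of positive volume of the form
\[
\Omega=\Big\{x\in\prod_{t=1}^\ell[0,l_t]:\ S_t-S_s\leq\lambda_{st}\text{ for all }0\leq s<t\leq\ell\Big\},
\]
where $l_t\in(0,\infty)$ and $\lambda_{st}\in(0,\infty]$. Its \emph{cut} at $\tau\in\{1,\dots,\ell\}$ is
\[
\Omega^\tau=\{x:\ (x_1,\dots,x_\tau,0,\dots,0)\in\Omega\ \text{ and }\ (0,\dots,0,x_{\tau+1},\dots,x_\ell)\in\Omega\}\supset\Omega.
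\]
We write $\mu$ for the uniform distribution on $\Omega$ and $\|\cdot\|$ for the norm of $L^2(\mu)$. We define the affine functions $X_t=\E_\mu S_t-S_t$.
\end{Def}

\begin{prop}\label{prop:polytope}
For every $q\geq1$ there are $\eta_0\in(0,1)$ and $m_0$ such that the following holds for all integers $m\geq m_0$ and all $\rho>0$. Let $\Omega$ be an interval polytope such that
\begin{itemize}
\item[(i)] $\Vol(\Omega^\tau)\leq m^q\,\Vol(\Omega)$ for every $\tau$;
\item[(ii)] $\|x_t\|\geq\rho$ for at least $m$ indices $t$.
\end{itemize}
Then $\|X_\ell\|\geq\rho m^{\eta_0}$.
\end{prop}

We prove Propositions~\ref{prop:polytope}, \ref{prop:graph} and~\ref{prop:local} in this order.

\subsection{Proof of Proposition~\ref{prop:polytope}}\label{sec:polytope}

Here is the idea. Suppose that the process $(X_t)$ has a very small range. By (i) and the FKG inequality, it can be made to increase across a given index $\tau$ on many scales at once, with probability at least $m^{-C}$. Interpolating between this event and a typical one, we keep a fraction $\theta$ of the increase with probability at least about $m^{-C\theta}$. For small $\theta$, this produces more points of increase than a process of small range can have.

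For a fixed $\tau$, a \emph{left event} is an increasing event of $(X_\tau-X_t)_{0\leq t<\tau}$. A \emph{right event} is an increasing event of $(X_t-X_\tau)_{\tau<t\leq\ell}$.

\begin{lem}\label{lem:fkg}
If each of $\kU_1,\dots,\kU_k$ is a left or a right event for $\tau$, then
\[
\mu\Big(\bigcap_{i}\kU_i\Big)\geq\frac{\Vol(\Omega)}{\Vol(\Omega^\tau)}\prod_i\mu(\kU_i).
\]
\end{lem}

\begin{proof}
Let $\kU$ be the intersection of the left events and $\kV$ that of the remaining ones. In the coordinates $(X_t-X_\tau)_{t\neq\tau}$, the set $\Omega$ is defined by bounds on coordinates and differences. Left events are decreasing and right events are increasing in these coordinates. Applying (F1) to each group gives $\mu(\kU)\mu(\kV)\geq\prod_i\mu(\kU_i)$.

Now use the coordinates $z_t=X_\tau-X_t$ for $t<\tau$ and $z_t=X_t-X_\tau$ for $t>\tau$. Each inequality defining $\Omega^\tau$ involves only one side of $\tau$, and it bounds a coordinate or a difference of two coordinates. So (F1) applies to the uniform distribution $\nu$ on $\Omega^\tau$. Moreover $\Omega=\Omega^\tau\cap\kC$, where $\kC$ is the event that the constraints with $s<\tau<t$ hold. These are lower bounds on $z_s+z_t$. Thus $\kC$, $\kU$ and $\kV$ are all increasing in $z$, and
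\[
\nu(\kC)\mu(\kU\cap\kV)=\nu(\kU\cap\kV\cap\kC)\geq\nu(\kU\cap\kC)\nu(\kV\cap\kC)=\nu(\kC)^2\mu(\kU)\mu(\kV).
\]
Since $\nu(\kC)=\Vol(\Omega)/\Vol(\Omega^\tau)$, the lemma follows.
\end{proof}

The next lemma selects the indices $\tau$ and the scales. It uses only Hilbert space geometry.

\begin{lem}\label{lem:tree}
Let $K\geq2$ and $N\geq1$ be integers, $L=4K+2$, $\e\in(0,1/2)$ and $A=\frac12e^{\e^2N/2}$. Let $I_0$ be a set of $L^{2N+1}$ indices with $\|X_t\|\leq A$ and $\|X_t-X_s\|\geq1$ for all distinct $s,t\in I_0$.

Then there is a complete $K$-ary tree of depth $N$ whose leaves are elements of $I_0$, with the following property. Each internal node $w$ carries a number $r_w\geq1/2$ and centered affine functions $Z_w,P_{w,0},\dots,P_{w,K}$ such that, for every $1\leq k\leq K$ and every leaf $\tau$ in the subtree of the $k$-th child of $w$,
\begin{itemize}
\item[(T1)] $r_w/2\leq\|X_\tau-Z_w\|\leq r_w$, and $\|P_{w,i}-Z_w\|\leq\e r_w$ for all $i$;
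\item[(T2)] $P_{w,i}$ is a convex combination of $(X_t)_{t<\tau}$ if $i<k$, and of $(X_t)_{t>\tau}$ if $i\geq k$.
\end{itemize}
\end{lem}

\begin{proof}
A \emph{state} is a triple $(I,Z,r)$ such that $I\subset I_0$, $\sharp I$ is a power of $L$, $Z$ is a centered affine function, and $\|X_t-Z\|\leq r$ for all $t\in I$. If $\sharp I\geq2$, then necessarily $r\geq1/2$. We start from $(I_0,0,A)$ and repeatedly make one of three moves, each of which divides $\sharp I$ by $L$.

(a) If at least half of the $t\in I$ satisfy $\|X_t-Z\|\leq r/2$, choose a set $I'$ of $\sharp I/L$ such indices and pass to $(I',Z,r/2)$.

Otherwise, choose $\sharp I/2$ indices in $I$ with $\|X_t-Z\|>r/2$. Split them in increasing order into $2K+1$ blocks
\[
J_0<I_1<J_1<\dots<I_K<J_K,
\]
each of size $\sharp I/L$. Let $P_i$ be the point nearest to $Z$ in the convex hull of $\{X_t:t\in J_i\}$.

(b) If $\|P_i-Z\|>\e r$ for some $i$, pass to $(J_i,P_i,r\sqrt{1-\e^2})$. This is a state, because projection onto a convex set satisfies $\|X_t-P_i\|^2\leq\|X_t-Z\|^2-\|P_i-Z\|^2$ for $t\in J_i$.

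(c) If $\|P_i-Z\|\leq\e r$ for all $i$, create a node carrying $r,Z,P_0,\dots,P_K$. Its $k$-th subtree is built from the state $(I_k,Z,r)$.

Along any line of descent, $\sharp I\geq L$ after $2N$ moves, so $r\geq1/2$ up to that time. Moves (a) and (b) multiply $r$ by at most $e^{-\e^2/2}$. By the choice of $A$, at most $N$ of the first $2N$ moves are of these two types. We can therefore stop each line after its $N$-th move of type (c), and take any element of the current set as the leaf. Properties (T1) and (T2) hold by construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:polytope}]
By scaling we may assume $\rho=2$. Given the other coordinates, $x_t$ is uniform on an interval with left endpoint $0$, so its conditional variance is a quarter of its conditional second moment. Hence
\begin{equation}\label{eq:sep}
\|X_t-X_s\|\geq\|x_t\|/2\qquad\text{for }s<t.
\end{equation}
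Choose an integer $K$ and then $\e\in(0,1/2)$, both depending only on $q$, so that $\theta=10^4/K$ and $L=4K+2$ satisfy
\begin{equation}\label{eq:param}
\theta(3q\log L+4)\leq\frac14,\qquad(K+1)\Big(\frac{80\e}{\theta}\Big)^2\leq\frac1{20}.
\end{equation}
Let $N$ be the largest integer with $L^{2N+1}\leq m$. For large $m$ we have $m\leq L^{3N}$. In Steps 1--3 we prove that
\begin{equation}\label{eq:max}
\max_t\|X_t\|>A:=\tfrac12e^{\e^2N/2}.
\end{equation}
Suppose not. By (ii) and \eqref{eq:sep}, Lemma~\ref{lem:tree} applies. For a leaf $\tau$ and one of its $N$ ancestors $w$, let $k(w,\tau)$ be the number of the child of $w$ that leads to $\tau$.

\medskip
\noindent\underline{Step 1}. We construct an event on which $X$ increases across $\tau$. Put
\[
\kD_w=\{|P_{w,i}-Z_w|\leq\theta r_w/80\text{ for all }0\leq i\leq K\}.
\]
Chebyshev's inequality, (T1) and \eqref{eq:param} give $\mu(\kD_w^c)\leq1/20$. Fix a leaf $\tau$, and for each ancestor $w$ define
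\begin{align*}
\kU_w&=\{X_\tau-P_{w,i}\geq r_w/40\text{ for all }i<k(w,\tau)\},\\
\kV_w&=\{P_{w,i}-X_\tau\geq r_w/40\text{ for all }i\geq k(w,\tau)\}.
\end{align*}
The first event contains $\kD_w\cap\{X_\tau-Z_w\geq r_w/20\}$, and the second contains $\kD_w\cap\{Z_w-X_\tau\geq r_w/20\}$. By (T1) and (F3), each has probability at least $1/4-1/20=1/5$. By (T2), $\kU_w$ is a left event and $\kV_w$ is a right event. Lemma~\ref{lem:fkg} and (i) show that $\kA_\tau=\Omega\cap\bigcap_w(\kU_w\cap\kV_w)$ satisfies
\begin{equation}\label{eq:A}
\mu(\kA_\tau)\geq m^{-q}25^{-N}\geq\exp\big(-(3q\log L+4)N\big).
\end{equation}

\medskip
\noindent\underline{Step 2}. We interpolate with a typical event. Let $\kB_\tau$ be the set of points of $\Omega$ at which
\begin{equation}\label{eq:typical}
\kD_w\text{ holds and }|X_\tau-Z_w|\leq3r_w
\end{equation}
for at least $N/2$ ancestors $w$ of $\tau$. For each $w$, condition \eqref{eq:typical} fails with probability at most $1/20+1/9<1/4$. By Markov's inequality, $\mu(\kB_\tau)\geq1/2$. Set $\kE_\tau=\theta\kA_\tau+(1-\theta)\kB_\tau$. From (F2), \eqref{eq:param} and \eqref{eq:A},
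\begin{equation}\label{eq:lower}
\mu(\kE_\tau)\geq\tfrac12e^{-N/4}\qquad\text{for every leaf }\tau.
\end{equation}

Given $x\in\Omega$ and $u\in\Z$, call the $k$-th child of $w$ \emph{marked} if, at the point $x$,
\begin{equation}\label{eq:marked}
\begin{gathered}
P_{w,j}-P_{w,i}\geq\theta r_w/40\quad\text{for all }i<k\leq j,\\
P_{w,k-1}\leq u+5r_w,\qquad P_{w,k}\geq u-5r_w.
\end{gathered}
\end{equation}
We claim that if $x\in\kE_\tau$ and $|X_\tau(x)-u|\leq1/2$, then the line from the root to $\tau$ contains at least $N/2$ marked children.

Write $x=\theta x'+(1-\theta)x''$ with $x'\in\kA_\tau$ and $x''\in\kB_\tau$. Take an ancestor $w$ for which \eqref{eq:typical} holds at $x''$, and let $k=k(w,\tau)$. For $i<k\leq j$, the affine function $P_{w,j}-P_{w,i}$ is at least $r_w/20$ at $x'$ and at least $-\theta r_w/40$ at $x''$. This gives the first line of \eqref{eq:marked}. The functions $X_\tau-P_{w,k-1}$ and $P_{w,k}-X_\tau$ are positive at $x'$ and at least $-4r_w$ at $x''$. Since $|X_\tau(x)-u|\leq1/2\leq r_w$, the second line follows, and the claim is proved.

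\medskip
\noindent\underline{Step 3}. We count marked children. Fix $x$ and $u$, and let $k_1<\dots<k_p$ be the marked children of a node $w$. If $p\geq3$, consider the $p-1$ numbers
\[
P_{w,k_1},\ P_{w,k_2},\ \dots,\ P_{w,k_{p-2}},\ P_{w,k_p-1}.
\]
Since $k_2,\dots,k_{p-1}$ are marked, each number exceeds the previous one by at least $\theta r_w/40$. Since $k_1$ and $k_p$ are marked, the first is at least $u-5r_w$ and the last is at most $u+5r_w$. Thus in all cases $p\leq400/\theta+2\leq K/16$.

A uniformly chosen leaf is reached by $N$ independent uniform choices of a child. So the proportion of leaves whose line contains at least $N/2$ marked children is at most $2^N16^{-N/2}=2^{-N}$.

By (F3), $\mu(|X_\tau|\geq(N+1)A)\leq e^{-N}$. Outside this event, the integer $u$ in the claim of Step~2 belongs to a fixed set of at most $2(N+1)A+2$ integers. Summing over $u$ and integrating over $x$, we obtain
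\[
K^{-N}\sum_{\tau}\mu(\kE_\tau)\leq e^{-N}+\big(2(N+1)A+2\big)2^{-N}\leq e^{-N/2}
\]
for large $N$, because $2A\leq e^{N/8}$ and $\log2-1/8>1/2$. This contradicts \eqref{eq:lower} and proves \eqref{eq:max}.

\medskip
\noindent\underline{Step 4}. We pass to the total sum. Choose $\tau$ with $\|X_\tau\|>A$. Since $X_0=0$, the event $\{X_\tau\geq A/10\}$ is a left event, while $\{X_\ell-X_\tau\geq0\}$ is a right event. By Lemma~\ref{lem:fkg} and (F3),
\[
\frac{m^{-q}}{4e}\leq\mu(X_\ell\geq A/10)\leq\exp\Big(1-\frac{A}{10\|X_\ell\|}\Big).
\]
Hence $\|X_\ell\|\geq A/(10q\log m+40)$. As $A\geq\frac12m^{\e^2/(6\log L)}$, the proposition holds with $\eta_0=\e^2/(7\log L)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:graph}}

Call the two vertices $a,b$ and their optimal path $\Gamma$.

\medskip
\noindent\underline{Step 1}. We identify the conditional law. Fix a self-avoiding path $\gamma$ from $a$ to $b$. Let $e_1,\dots,e_\ell$ be, in order, its edges with non-degenerate weights, and put $x^\gamma=(\omega_{e_t}-\underline\omega_{e_t})_{t=1}^\ell$. Paths with $\ell=0$ do not contribute to $\{\kN\geq m\}$ and are ignored. Given the weights off $\gamma$, let $\Omega_\gamma$ be the set of possible values of $x^\gamma$ for which $\gamma$ is optimal.

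The path $\gamma$ is optimal if and only if none of its subpaths costs more than a path that has the same endpoints and uses no edge of $\gamma$. Necessity is clear. For sufficiency, split any competitor into edges of $\gamma$ and excursions using no edge of $\gamma$. Each piece costs at least as much as the subpath of $\gamma$ between its endpoints, and these subpaths cover $\gamma$.

These conditions are upper bounds on sums of consecutive coordinates of $x^\gamma$, and the bounds are determined by the weights off $\gamma$. So $\Omega_\gamma$ is either a null set or an interval polytope. By uniqueness, $\{\Gamma=\gamma\}=\{x^\gamma\in\Omega_\gamma\}$ up to a null event. Let $\kF$ be the $\sigma$-field generated by $\Gamma$ and the weights off $\Gamma$. Conditionally on $\kF$, the vector $x^\Gamma$ is then uniform on $\Omega_\Gamma$, and $T$ equals $S_\ell$ plus a constant.

\medskip
\noindent\underline{Step 2}. We bound the volumes of the cuts. Given the weights off $\gamma$, the vector $x^\gamma$ is uniform on a box containing $\Omega_\gamma^\tau$. Therefore
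\begin{equation}\label{eq:cut}
\E\sum_\tau\frac{\Vol(\Omega_\Gamma^\tau)}{\Vol(\Omega_\Gamma)}\leq\sum_\gamma\sum_\tau\P(x^\gamma\in\Omega_\gamma^\tau)=\E\,\sharp\{(\gamma,\tau):x^\gamma\in\Omega^\tau_\gamma\}.
\end{equation}
Suppose that $x^\gamma\in\Omega_\gamma^\tau$, and let $v$ be the vertex of $\gamma$ immediately after $e_\tau$. When the weights of $\gamma$ after $v$ are lowered to their minimal values, $\gamma$ is optimal, and hence so is its part from $a$ to $v$. Restoring those weights does not change the cost of that part and makes no path cheaper. Thus that part is optimal for the actual weights. The same argument applies to the part from $v$ to $b$.

By uniqueness of optimal paths, $v$ determines the pair $(\gamma,\tau)$. So \eqref{eq:cut} is at most $m^q$. By Markov's inequality, with probability at least $1-1/m$,
\begin{equation}\label{eq:goodcut}
\Vol(\Omega_\Gamma^\tau)\leq m^{q+1}\Vol(\Omega_\Gamma)\qquad\text{for all }\tau.
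\end{equation}

\medskip
\noindent\underline{Step 3}. Condition on $\kF$ and assume \eqref{eq:goodcut}. Let $\eta_0$ be given by Proposition~\ref{prop:polytope} for $q+1$, and put $\eta=\eta_0/3$ and $\rho'=\rho/(\log m)^2$.

If $\|x_t\|\geq\rho'$ for at least $m$ indices, then the conditional standard deviation of $T$ is at least $\rho'm^{\eta_0}$. By the density bound in (F3),
\[
\P(|T-u|\leq\rho m^\eta\mid\kF)\leq2m^{-2\eta}(\log m)^2.
\]
Otherwise, $\kN\geq m$ forces $x_t\geq\rho$ for some $t$ with $\|x_t\|<\rho'$. Both the mean and the standard deviation of such a coordinate are less than $\rho'$, and $\ell\leq m^q$. The tail bound in (F3) gives
\[
\P(\kN\geq m\mid\kF)\leq m^q\exp(2-(\log m)^2).
\]
For large $m$, these two bounds and $1/m$ add up to at most $m^{-\eta}$.\qed

\subsection{Proof of Proposition~\ref{prop:local}}\label{sec:poisson}

Moving a Poisson point changes the cost of every step at that point, so the Euclidean model does not come with independent edge weights. We obtain them from small configurations in which certain points can be traversed in only one way.

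Let $\bS$ be a maximal $\frac1{10}$-separated subset of the unit sphere. Fix $\delta\in(0,1/20)$ with $2(1+2\delta)^\alpha<(2-2\delta)^\alpha$. Since $(k-2\delta)^\alpha/k$ increases with $k$,
\begin{equation}\label{eq:delta}
k(1+2\delta)^\alpha<(k-2\delta)^\alpha\qquad\text{for all }k\geq2.
\end{equation}

\begin{Def}
Let $M\geq 2$ be an integer. A \emph{star} consists of one point in $\B(\delta)$ and one point $p_{v,i}$ in each of the disjoint balls $\B(iv,\delta)$, where $v\in\bS$ and $1\leq i\leq2M$. The points $p_{v,M}$ are its \emph{joints}. The \emph{weight} of the joint $p_{v,M}$ is
\[
|p_{v,M}-p_{v,M-1}|^\alpha+|p_{v,M+1}-p_{v,M}|^\alpha.
\]
\end{Def}

\begin{lem}\label{lem:star}
There are $M$ and $R>3M$, depending only on $d$ and $\alpha$, with the following property. Suppose that a locally finite configuration meets $\B(R)$ exactly in a star. Let $\gamma$ be an optimal self-avoiding path in it with both endpoints outside $\B(R)$.
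\begin{itemize}
\item[(a)] If $\gamma$ contains a joint $p_{v,M}$, then its neighbors in $\gamma$ are $p_{v,M-1}$ and $p_{v,M+1}$. The path never steps directly between $p_{v,M-1}$ and $p_{v,M+1}$.
\item[(b)] If $\gamma$ visits the star, then it contains a joint.
\end{itemize}
\end{lem}

Tile $\R^d$ by cubes of side $(\log n)^{-2}$. A \emph{cell} is a cube of the tiling contained in $\B(\sqrt n)\setminus\B(\sqrt n/2)$. A \emph{star in a cell} $Q$ is a star scaled by $h=(\log n)^{-2}/(3R)$ and translated to the center of $Q$. The image of $\B(R)$ lies inside $Q$, so Lemma~\ref{lem:star} applies whenever $\Xi\cap Q$ is a star in $Q$.

\begin{lem}\label{lem:mixture}
For large $n$ there are $\pi,\rho\geq(\log n)^{-C}$ such that, for each cell $Q$, the law of $\Xi\cap Q$ is a mixture $\pi\mathsf P_Q+(1-\pi)\mathsf P'_Q$ of two probability measures with the following property. Under $\mathsf P_Q$ the configuration is a star in $Q$, and given its points other than the joints, the weights of the joints are independent and uniform on intervals of length $2\rho$.
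\end{lem}

Both lemmas are proved in the Appendix. We now sample $\Xi$ as follows. Each cell is independently declared \emph{special} with probability $\pi$. Special cells are filled according to $\mathsf P_Q$, the other cells according to $\mathsf P_Q'$, and the rest of space by a Poisson process, all independently. From now on, ``joint'' means a joint of a special cell. A joint is \emph{heavy} if its weight lies in the upper half of its interval. Let $\kN$ be the number of heavy joints on $\Gamma(a,0)$, and put $m=\lceil n^{1/4}\rceil$. We use the event $\kR_n$ with $\kappa=1/4$.

\medskip
\noindent\underline{Step 1}. We show that
\begin{equation}\label{eq:many}
\P(\kN\geq m)\geq(\log n)^{-C}.
\end{equation}
Call a step \emph{long} if its length $l$ is at least $1/\log n$. For large $n$, a long step whose midpoint lies in a cell $Q$ becomes strictly cheaper when any point of $Q$ is inserted into it, because $2(l/2+\sqrt d(\log n)^{-2})^\alpha<l^\alpha$.

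Let $\kE_Q$ be the event that $\Xi$ meets both $\B(\log n)$ and $\B(a,\log n)$, and that the optimal path from $D(a)$ to $D(0)$ in $\Xi\setminus Q$ has a long step with midpoint in $Q$. This event depends only on $\Xi\setminus Q$. Suppose that it occurs, that $Q$ is special, and that all the joints in $Q$ are heavy. Then the points of $Q$ strictly reduce the passage time, so $\Gamma(a,0)$ visits $Q$. By Lemma~\ref{lem:star}(b), it contains a heavy joint in $Q$. By independence,
\begin{equation}\label{eq:firstmoment}
\E\kN\geq\pi2^{-\sharp\bS}\sum_Q\P(\kE_Q).
\end{equation}

Assume $\kR_n$. By (R3), for each $r\in[0.6\sqrt n,0.9\sqrt n]$ the path $\Gamma(a,0)$ has a vertex within $C\log n$ of $\partial\B(r)$. By (R1), one of the next $\lfloor\log n\rfloor$ steps is long, since otherwise a unit ball would contain more than $\log n$ points. The midpoint of the first such step is also within $C\log n$ of $\partial\B(r)$. The cell $Q$ containing this midpoint has no point of $\Xi$, by optimality, so $\kE_Q$ occurs. Taking radii spaced by $(\log n)^2$ gives at least $c\sqrt n/(\log n)^2$ different such cells. Hence \eqref{eq:firstmoment} yields $\E\kN\geq\sqrt n(\log n)^{-C}$.

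On $\kR_n$, the part of $\Gamma(a,0)$ after its first visit to $\B(\sqrt n)$ costs at most $\sqrt n(\log n)^C$, by (R2). Each joint on it is followed by a step of length at least $h/2$. So $\kN\leq\sqrt n(\log n)^C$ on $\kR_n$. Counting cells shows that $\kN\leq n^d$ always. Therefore
\[
\E\kN\leq m+\sqrt n(\log n)^C\,\P(\kN\geq m)+n^{-d},
\]
and \eqref{eq:many} follows.

\medskip
\noindent\underline{Step 2}. We pass to a finite graph. Let $\kG$ be the $\sigma$-field generated by the set of special cells and by all points of $\Xi$ other than the joints. The variable $W$ is $\kG$-measurable. Let $G$ be the complete graph on the points of $\Xi\cap\B(5n)$ that are not joints. An edge $\{p,p'\}$ has weight $|p-p'|^\alpha$, except that an edge $\{p_{v,M-1},p_{v,M+1}\}$ in a special cell receives the weight of the joint between its endpoints.

Given $\kG$, these weights are independent and uniform on intervals, most of which are single points. Reinserting the joints maps the self-avoiding paths of $G$ injectively to self-avoiding paths of $\Xi$ with the same cost. Hence optimal paths in $G$ are almost surely unique.

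Let $\kH\in\kG$ be the event that $G$ has at most $m^{4d+4}$ vertices and that $\Xi$ has a point within $\log n$ of each of $a$, $0$ and $b$. By (R1), $\kR_n\subset\kH$. On $\kH$, let $T_1$ and $T_2$ be the passage times in $G$ from $D(0)$ to $D(a)$ and to $D(b)$. On $\kR_n$, (R3) and Lemma~\ref{lem:star}(a) show that $\Gamma(a,0)$ and $\Gamma(0,b)$ come from paths of $G$. So on $\kR_n$ we have $T_1+T_2=\T(a,0,b)$, and $\kN$ agrees with the count in Proposition~\ref{prop:graph} for $T_1$.

Let $u_1,u_2$ be conditional medians of $T_1,T_2$ given $\kG$. Apply Proposition~\ref{prop:graph} conditionally, with $q=4d+4$, and put $\Delta=\rho m^\eta/2$. With \eqref{eq:many} we get
\begin{equation}\label{eq:T1}
\P(\kH\cap\{|T_1-u_1|\geq2\Delta\})\geq\P(\kN\geq m)-n^{-2d}-m^{-\eta}\geq(\log n)^{-C}.
\end{equation}

\medskip
\noindent\underline{Step 3}. We check that $T_2$ cannot cancel the fluctuation of $T_1$. Both are increasing functions of the joint weights, which are conditionally uniform on a box, so (F1) applies. We claim that, on $\kH$,
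\begin{equation}\label{eq:harris}
\P(|T_1+T_2-W|\geq\Delta\mid\kG)\geq\tfrac14\P(|T_1-u_1|\geq2\Delta\mid\kG).
\end{equation}
If $|W-u_1-u_2|\geq\Delta$, the event on the left contains $\{T_1\geq u_1,T_2\geq u_2\}$ or $\{T_1\leq u_1,T_2\leq u_2\}$. Each of these has conditional probability at least $1/4$. Otherwise it contains both of the disjoint events
\[
\{T_1\geq u_1+2\Delta,\ T_2\geq u_2\}\quad\text{and}\quad\{T_1\leq u_1-2\Delta,\ T_2\leq u_2\},
\]
whose conditional probabilities sum to at least $\frac12\P(|T_1-u_1|\geq2\Delta\mid\kG)$. This proves \eqref{eq:harris}.

Finally, $\Delta\geq n^{\eta/5}$ for large $n$. Combining \eqref{eq:T1}, \eqref{eq:harris} and $\P(\kR_n^c)\leq n^{-2d}$ proves the proposition with $\zeta=\eta/5$, which depends only on $d$.\qed

\section{Appendix}

\subsection{Proof of Proposition~\ref{prop:regular}}

A ball of radius $\frac12\log n$ is empty with probability $\exp(-c(\log n)^d)$. A ball of radius $1+\sqrt d$ contains more than $\log n$ points with probability at most $\exp(-c\log n\log\log n)$. Both bounds decay faster than any power of $n$, so a union bound over centers in $\Z^d\cap\B(10n)$ gives (R1).

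Assume (R1). Divide the segment $[x,y]$ into at most $1+|x-y|$ pieces of length at most one, and apply $D$ to the division points. The resulting path has steps of length at most $3\log n$, which gives the first bound in (R2). By (F4) and a union bound, outside an event of superpolynomially small probability,
\[
\big|\T(x,y)-\g|x-y|\big|\leq(20n)^{1/2+\kappa/2}
\]
for all $x,y\in\Z^d\cap\B(10n)$ with $|x-y|\geq\sqrt n$. The first bound in (R2) handles closer pairs and the error from rounding to $\Z^d$. This gives the second bound.

Property (R3) is a deterministic consequence of (R1) and (R2). Consider a step of an optimal path that starts at $p\in\B(5n)$ and has length $l\geq2\log n$. By (R1), there is a Poisson point within $\log n$ of the point of this segment at distance $2\log n$ from $p$. Optimality gives $l^\alpha\leq(3\log n)^\alpha+(l-\log n)^\alpha$, which forces $l\leq C\log n$ because $\alpha>1$.

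If $\Gamma(x,y)$ left $\B(5n)$ for some $x,y\in\B(2n)$, its first vertex $p$ outside would therefore lie in $\B(6n)$. Then (R2) would give
\[
6\g n-2n^{1/2+\kappa}\leq\T(x,p)+\T(p,y)=\T(x,y)\leq4\g n+n^{1/2+\kappa},
\]
which is false for large $n$.\qed

\subsection{Proof of Lemma~\ref{lem:star}}

Call $\{p_{v,i}\}_{i=1}^{2M}$ the arm $v$. We first choose $M\geq200$ large, and then $R$ large depending on $M$.

Consider a step of $\gamma$ between $p_{v,i}$, with $i\geq M$, and another point of the star. Any two points of the star can be joined along the arms at cost at most $4M\cdot2^\alpha$. A point of the star that is not on the arm $v$ is at distance at least $M/20-1$ from $p_{v,i}$, and $(M/20-1)^\alpha>4M\cdot 2^\alpha$ for large $M$. So the other point is on the arm $v$. By \eqref{eq:delta}, it is $p_{v,i\pm1}$.

Next consider a step between a point $p$ of the star and a point $z\notin\B(R)$, and put $\hat z=z/|z|$. Uniformly over points $p'$ of the star,
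\[
|z-p'|=|z|-\langle p',\hat z\rangle+O(M^2/R).
\]
By maximality of $\bS$, some point $p^*=p_{v,2M}$ satisfies $\langle p^*,\hat z\rangle\geq1.99M-\delta$. If $\langle p,\hat z\rangle\leq1.98M$, then for large $R$ we have $|z-p|\geq|z-p^*|+1$, and so
\[
|z-p|^\alpha-|z-p^*|^\alpha\geq(R/2)^{\alpha-1}>(5M)^\alpha\geq|p-p^*|^\alpha.
\]
This contradicts optimality. Hence $\langle p,\hat z\rangle>1.98M$, which implies
\begin{equation}\label{eq:entry}
p=p_{v,i}\quad\text{for some }v\in\bS\text{ and }i>M,\qquad\text{with }\langle v,\hat z\rangle\geq0.98.
\end{equation}
These two observations prove (a).

For (b), take a maximal run of consecutive vertices of $\gamma$ in the star. Let $z,z'\notin\B(R)$ be the two vertices adjacent to the run, labeled so that $|z|\geq|z'|$. If the run contains no joint, then by the above it stays on a single arm $v$. By \eqref{eq:entry}, both $\hat z$ and $\hat z'$ are within $0.2$ of $v$, so $\langle z,z'\rangle\geq0.9|z||z'|$. Then
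\[
|z-z'|^2\leq|z|^2-0.8|z||z'|\leq(|z|-0.4|z'|)^2.
\]
For large $R$ this gives $|z-z'|<|z|-3M$. The step from $z$ to $z'$ is thus shorter than the step from $z$ to the star, again contradicting optimality.\qed

\subsection{Proof of Lemma~\ref{lem:mixture}}

The probability that $\Xi\cap Q$ is a star in $Q$ equals
\[
e^{-\Vol(Q)}\Vol(\B(\delta h))^{1+2M\sharp\bS}\geq(\log n)^{-C}.
\]
Given this event, the points are independent and uniform in their balls. Undo the translation and scaling, and condition on the points other than the joints. The weight of the joint on the arm $v$ is $F(p_{v,M})$, where
\[
F(p)=|p-p_{v,M-1}|^\alpha+|p-p_{v,M+1}|^\alpha,\qquad p\in\B(Mv,\delta).
\]
Both distances lie in $[0.9,1.1]$. Hence $|\nabla F|\leq C$, and the Hessian of $F$ has its eigenvalues in $[c,C]$, uniformly in the conditioning.

It follows that $|\partial_vF(p_0)|\geq c$ for at least one of the two points $p_0=(M\pm\delta/2)v$. Take a cylinder centered at $p_0$ with axis $v$, of small fixed length and much smaller fixed radius. On every full segment of the cylinder parallel to $v$, the function $F$ is monotone, has slope at most $C$ in absolute value, and takes all values in $[F(p_0)-\rho_0,F(p_0)+\rho_0]$. Here $\rho_0>0$ is a constant. By Fubini's theorem, the law of $F(p_{v,M})$ is at least $c_0$ times the uniform distribution on this interval, for a constant $c_0>0$.

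Define $\mathsf P_Q$ as follows. Sample the points other than the joints uniformly in their balls. Then sample the weights independently and uniformly in these intervals. Finally, sample each joint from its conditional law given its weight, and map the star to $Q$. The law of $\Xi\cap Q$ given that it is a star is at least $c_0^{\sharp\bS}\mathsf P_Q$. The lemma follows with $\rho=\rho_0h^\alpha$.\qed

\subsection{Proof of Theorem~\ref{thm:lattice}}

Let $f$ be the density. On each dyadic interval of length $2^{-k}$, let $f_k$ be the infimum of $f$ over that interval. Then $f_k\uparrow f$ almost everywhere, so $f=f_0+\sum_{k\geq1}(f_k-f_{k-1})$ is a countable mixture of uniform densities. We may therefore first sample i.i.d.\ intervals $[\underline\omega_e,\overline\omega_e]$, and then sample each weight $\omega_e$ uniformly in its interval. Choose $\rho>0$ with $\P(\omega_e<\underline\omega_e+\rho)\leq(8d)^{-2}$.

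Let $n$ be the $\ell^1$ norm of $x$. The probability that some self-avoiding path from $0$ with $k$ edges has at least $k/2$ edges with $\omega_e<\underline\omega_e+\rho$ is at most $(2d)^k2^k(8d)^{-k}=2^{-k}$. Also $\E\T^{\rm lat}(0,x)\leq Cn$. Hence, with probability at least $1-C/n$, there is no such path with $k\geq n$, and $\T^{\rm lat}(0,x)<\rho n^2/2$. On this event the optimal path stays in $[-n^2,n^2]^d$, and it has at least $n/2$ edges with $\omega_e\geq\underline\omega_e+\rho$.

Condition on the intervals, and apply Proposition~\ref{prop:graph} to this box with $m=\lceil n/2\rceil$ and $q=2d+1$. Optimal paths are unique because the weights are continuous. For every $u$ we obtain
\[
\P\big(|\T^{\rm lat}(0,x)-u|\leq\rho m^\eta\big)\leq m^{-\eta}+C/n.
\]
The theorem follows for any $\beta<\eta$.\qed

\end{document}
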